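# The sharp threshold for anisotropic bootstrap percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $(a_1,\dots,a_d)$ model of bootstrap percolation, a site sees the $a_i$ nearest sites on each side along the $i$th axis, and becomes infected when at least half of these neighbours are infected. Van Enter and Fey found the order of the metastability threshold for $d=2,3$ and conjectured that the threshold is sharp. We prove this for every $d\ge2$ and all $a_1,\dots,a_d$, and we compute the constant explicitly. The formula confirms their monotonicity conjecture in two dimensions and disproves the one in three dimensions.

## 1. Introduction

Fix $d\ge2$ and integers $1\le a_1\le\dots\le a_d$, and put $r=a_1+\dots+a_d$. The *neighbours* of $v\in\mathbb Z^d$ are the $2r$ sites $v\pm je_i$ with $1\le j\le a_i$. We call $a_i$ the *reach* of direction $i$. The initially infected set $A$ contains each site independently with probability $p$. A site becomes infected once it has $r$ infected neighbours, and then stays infected. Let $P(L,p)$ be the probability that $A\cap[L]^d$ infects all of $[L]^d$, and let $L_c(p)=\min\{L:P(L,p)\ge1/2\}$. Write $\exp_m$ and $\log_m$ for $m$-fold iterates, and put
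$$f(p)=\begin{cases}p^{-a_1}&\text{if }a_1=a_2,\\ p^{-a_1}\log^2(1/p)&\text{if }a_1<a_2.\end{cases}$$

### Previous results

Van Enter and Fey [13] showed that $\log_{d-1}L_c=\Theta(f(p))$ for $d\le3$, and Blanquicett [5] extended this to all $d$. The universality theorems [2, 6] cover far more general rules, but do not give sharp constants. Convergence of $\log_{d-1}L_c/f(p)$ was known in the following cases.

* **The nearest-neighbour models $(1,\dots,1)$.** This is due to Holroyd [14] for $d=2$, to Balogh, Bollobás and Morris [4] for $d=3$, and to Balogh, Bollobás, Duminil-Copin and Morris [3] for all $d$.
* **The planar models $(1,b)$.** Duminil-Copin and van Enter [9] treated $(1,2)$, and their method extends to $(1,b)$; see [12] for the constant and [10] for lower-order terms.
* **The planar models $(a,a)$.** These belong to the isotropic class of Duminil-Copin and Hartarsky [11], whose paper supersedes a draft of Duminil-Copin and Holroyd. There the constant is defined by a variational problem.

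To our knowledge no other case was known. The three-dimensional problem is conjectured in [13] and listed as open in [12]. The authors of [3] also ask for sharp thresholds for more general neighbourhoods in higher dimensions.

### The new result

Consider the process on $\mathbb Z$ in which a site becomes infected when $a$ of the $2a$ other sites within distance $a$ are infected. Call a set $T$ of exactly $a$ integers *spreading* if it infects all of $\mathbb Z$. Call $u\in T$ a *centre* of $T$ if $T\subset[u-a,u+a]$. Up to translation, let $\sigma_a$ be the number of spreading sets, and let $\tau_a$ be the number of spreading sets with a marked centre.

Spreading sets have diameter at most $2a$, so these numbers are finite. For $a=1,2,3,4$, direct enumeration gives $(\sigma_a,\tau_a)=(1,1),(4,4),(14,14),(49,48)$. Put
$$\kappa(a)=\sigma_a+(r-a)\tau_a .$$
For $t>0$ let $\beta(t)$ be the positive root of
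$$\beta^2=(1-w^{r-1})\beta+w^{r-1}(1-w),\qquad w=e^{-t}.\tag{1}$$

**Theorem 1.** *Let*
$$\lambda=\begin{cases}\dfrac{(a_2-a_1)^2}{4\kappa(a_1)}&\text{if }a_1<a_2,\\[2ex] \dfrac{\pi^2}{6\kappa(a_1)}&\text{if }a_1=a_2\ge2,\\[2ex] \displaystyle\int_0^\infty-\log\beta(t)\,dt&\text{if }a_1=a_2=1.\end{cases}$$
*For every $\varepsilon>0$, as $p\to0$,*
$$P(L,p)\to\begin{cases}0&\text{if }L\le\exp_{d-1}\big((1-\varepsilon)\lambda f(p)\big),\\ 1&\text{if }L\ge\exp_{d-1}\big((1+\varepsilon)\lambda f(p)\big).\end{cases}$$

In the third case $\lambda$ is the constant $\lambda(r,r)$ of [3]. So the $(1,1,2)$ model, which is the main example of [13], has the same constant as the nearest-neighbour model in four dimensions. Here are some values.

| model | $(2,3)$ | $(1,1,2)$ | $(2,2,2)$ | $(2,3,4)$ | $(1,b,c)$, $b\ge2$ |
|---|---|---|---|---|---|
| $\lambda$ | $1/64$ | $\approx0.3198$ | $\pi^2/120$ | $1/128$ | $\frac{(b-1)^2}{4(1+b+c)}$ |

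**Corollary 2.** *Of the conjectures in [13, Section 3]:*

1. *The existence of a sharp constant for every $(a,b)$ model and every $(a,b,c)$ model is true.*
2. *The strict increase of the $(a,b)$ constant in $b$, for $b>a$, is true.*
3. *The assertion that $a'\ge a$, $b'>b$, $c'\ge c$ forces the threshold of $(a',b',c')$ to be at least that of $(a,b,c)$ is false.*

*Proof.* Part 1 is Theorem 1. For part 2, $(b-a)^2/(\sigma_a+b\tau_a)$ is increasing in $b$. For part 3, the models $(1,2,2)$ and $(1,3,17)$ have the same $f$, and their constants are $1/20$ and $1/21$. ∎

As in [13], we treat only the threshold $r=\sum a_i$.

### Method

The main task is to estimate the probability of nucleation on a two-dimensional face, allowing for help from the other dimensions. We use the subcluster lemma of Aizenman and Lebowitz [1], the slicing of Cerf and Cirillo [8], and Holroyd's recursion [14]. We also use strips infected on both sides as in [3], and the growth schemes of [9, 14, 15].

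Two further points make the general case tractable.

* We slice into slabs much thicker than a critical droplet. A droplet then feels only one side of its slab, and dimensional reduction becomes a union bound that loses nothing in the constant. (An induction on crossings is also used, for coarse bounds, in [2].)
* For unequal reaches we charge the cost of growth to disjoint blocks of columns. These are independent, so no hierarchy is needed.

### Conventions

Distances are in $\ell^\infty$, $\mathbb N=\{0,1,\dots\}$, $\rho=2a_d$ and $\Lambda=\log(1/p)$. Constants $c,C>0$ do not depend on $p$, which is always small in terms of all other parameters. Put
$$W=2\lambda f(p),\qquad k=\lceil p^{-3a_d}\rceil .$$

The only results used without proof are three standard inequalities [7].

* *Harris:* increasing events are positively correlated, and so are decreasing events.
* *BK:* the probability that several increasing events, each depending on finitely many sites, have disjoint witnesses in $A$ is at most the product of their probabilities.
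* *Janson:* the probability that $A$ contains no member of a finite family of finite sets is at most $\exp(-\sum_Z p^{|Z|}+\sum p^{|Z\cup Z'|})$. The second sum is over distinct intersecting members.

## 2. Clusters

A set is *connected* if it is connected when sites at distance at most $\rho$ are joined. The *$i$-range* of a finite set $S$ is the smallest interval containing its $i$th coordinates. We write $\ell_i(S)$ for the difference of its endpoints, so $\operatorname{diam}S=\max_i\ell_i(S)$.

A *domain* is a product $Q=\prod I_i$ of integer intervals such that $|I_i|\ge a_i+1$ for all $i$ and $I_i=\mathbb Z$ for some $i$. We regard all sites outside $Q$ as infected. A site $v\in Q$ has $o_i(v)\le a_i$ neighbours outside $Q$ along axis $i$.

Direction $i$ is *free* if $I_i=\mathbb Z$. Each finite endpoint of an $I_i$ defines a *wall*. A set *touches* a wall if one of its sites has a neighbour beyond it.

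An *orthant* is a domain in which each $I_i$ is $\mathbb Z$ or a half-line. Its *rank* is the number of free directions. Its *edge* is the set of sites whose non-free coordinates are all endpoints.

A *cluster* of $Q$ is a finite nonempty connected set $S\subset Q$, divided into *seeds* and linearly ordered *new sites*, with the following property: each new site has at least $r$ neighbours that are seeds, earlier new sites, or outside $Q$. The cluster *occurs* if its seeds lie in $A$. Subsets of $S$ inherit the division and the order, and a subset that is then a cluster is a *subcluster*. An *$n$-cluster* is a cluster with diameter in $[n,3n]$.

The following facts are immediate.

* If $Q'\subset Q$ is a domain, every component of $S\cap Q'$ is a cluster of $Q'$. This remains true if we first delete a final segment of the new sites.
* If we remove a wall that $S$ does not touch, then $S$ is a cluster of the larger domain.
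* If $A\cap[L]^d$ infects $[L]^d$, then $[L]^d$ is an occurring cluster of $\mathbb Z^d$.

**Lemma 3.** *A cluster $S$ with $|S|\ge2$ is either the union of two disjoint subclusters, or a subcluster together with one new site. Consequently, if $\phi$ is $\operatorname{diam}$ or some $\ell_i$, and $\phi(S)\ge n\ge\rho$, then some subcluster has $n\le\phi\le3n$.*

*Proof.* Start with the family of single seeds. Whenever two members are within distance $\rho$, merge them. When no merge is possible, take the next new site. It has at least one neighbour in the current members. These neighbours are pairwise within distance $\rho$, so they lie in one member, to which we add the site. Since $S$ is connected, the procedure ends with the single member $S$, and its last step gives the first claim. A minimal subcluster with $\phi\ge n$ therefore has $\phi\le2n+\rho$. ∎

**Lemma 4 (slabs).** *Let $S$ be a cluster of an orthant $Q$ that has a free direction other than $i$. Let $n\ge\rho$, and let $[j,j']$ be an interval of at least $5n$ integers in the $i$-range of $S$. Then $S\cap\{j\le v_i\le j'\}$ contains an $n$-cluster of one of the two orthants obtained from $Q$ by replacing $I_i$ with $[j,\infty)$ or $(-\infty,j']$.*

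*Proof.* By connectedness, some component of $S\cap\{j\le v_i\le j'\}$ has $\ell_i\ge5n-2\rho\ge n$. It is a cluster of the domain $Q\cap\{j\le v_i\le j'\}$, so it contains an $n$-cluster of that domain. This is too small to touch both walls in direction $i$, so one of them can be removed. ∎

**Lemma 5.** *Let $S$ be a cluster with $m$ seeds, and let $I_i$ be $\mathbb Z$ or a half-line. Suppose that each new site $v$ has $o_l(v)<a_l$ for some $l\ne i$. Then $\ell_i(S)\le\rho m$. If $I_i=\mathbb Z$, adding a new site as in Lemma 3 does not change the $i$-range. In particular, $\operatorname{diam}S\le\rho m$ in an orthant of rank at least two.*

*Proof.* We may assume that $I_i=\mathbb Z$ or $I_i=\mathbb N$. Put $\psi(v)=v_i$ in the first case and $\psi(v)=\max(v_i,\rho)$ in the second.

Suppose a new site $v$ is added to a subcluster $S'$, and $v_i$ is outside the $i$-range of $S'$. Along the other axes, $v$ has fewer than $r-a_i$ neighbours in $S'\cup Q^c$. So along axis $i$ it has more than $a_i$, and hence some on each side. This forces $I_i=\mathbb N$ and $v_i<a_i$, and $S'$ must contain a site with $i$th coordinate below $2a_i$.

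Thus adding $v$ never enlarges the range of $\psi$. A merge adds at most $\rho$ to the sum of the lengths of the two ranges. By induction the range of $\psi$ on $S$ has length at most $\rho(m-1)$, and the lemma follows. ∎

## 3. Keys

Consider an orthant of rank one whose free coordinate $x$ has reach $a$. Identify its edge $E$ with $\mathbb Z$. To become infected, a site of $E$ needs $a$ infected neighbours in the orthant. Any other site needs at least $a+1$.

A *key* is either a spreading subset of $E$, or a set obtained from one by moving a centre to one of its $r-a$ neighbours in the orthant off $E$. There are exactly $\kappa(a)$ keys up to translation. Each has $a$ sites and diameter at most $\rho$. Keys play the role of the helping sets in [11].

In the process on $\mathbb Z$, a site outside the convex hull of the infected set can be infected only if it is adjacent to $a$ consecutive infected sites. So a spreading set produces $a$ consecutive infected sites without leaving its convex hull, and a set whose infection leaves its hull infects all of $\mathbb Z$. A moved centre is reinfected at the first step. Hence *a key infects any segment of $E$ containing its $x$-range, without using new infections outside that segment.*

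**Lemma 6.** *Let $S$ be a cluster of this orthant with at most $a$ seeds and diameter greater than $\rho a$. Then its seed set $Z$ is a key and $\operatorname{diam}S=\ell_x(S)$. Moreover, each value in the $x$-range of $S$ but not in that of $Z$ is the $x$-coordinate of a new site.*

*Proof.* Lemma 5 bounds the other $\ell_i(S)$ by $\rho a$, so $\operatorname{diam}S=\ell_x(S)>2a$. There is a new site, since otherwise the diameter is less than $\rho a$. The first new site $v$ must lie on $E$, and $Z$ must consist of $a$ neighbours of $v$. If $a=1$, then $Z$ is a key.

Let $a\ge2$, and let $H$ be the hyperplane through $v$ orthogonal to $E$. A site outside $E\cup H$ has at most two neighbours in $E\cup H$, so $S\subset E\cup H$. Sites of $E\setminus\{v\}$ have no neighbours in $H\setminus E$. So on $E$ the infection follows the process on $\mathbb Z$ started from $T=(Z\cap E)\cup\{v\}$.

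Since $\ell_x(S)>2a$, this infection leaves the hull of $T$. Thus $T$ infects $\mathbb Z$, and $|T|\ge a$. If $|T|=a$, then $T$ is spreading with centre $v$. If $|T|=a+1$, then $Z\subset E$ is spreading. In both cases $Z$ is a key.

Finally, a new site outside the current $x$-range needs all $a$ of its neighbours on one side along the $x$-axis. So it extends the range by exactly one. ∎

Now let $Q=\mathbb Z^2\times\mathbb N^{d-2}$, with coordinates $(x,y,z)$. Here $x$ and $y$ are any two of the $d$ directions, with reaches $a$ and $b$. A *row* is a hyperplane $y=j$, and a *column* is a hyperplane $x=j$. A column is *active* for a cluster if it contains a new site of that cluster. Fix an integer $K>3\rho a_d$.

* An *up-key* for row $j$ is a key of $Q\cap\{y\ge j\}$. A *down-key* is a key of $Q\cap\{y\le j\}$.
* An *excess set* at row $j$ is a set of $a+1$ sites, of diameter at most $3K$, within distance $4K$ of the line $\{y=j,\ z=0\}$.
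* A *clump* is a set of $\lceil K/\rho\rceil$ sites of diameter at most $3K$.

By Lemma 5, the seeds of a $K$-cluster of an orthant of rank at least two contain a clump.

**Lemma 7 (crossing rows).** *Let $S$ be a cluster of $Q$, and let $[j,j']$ be an interval of at least $5K$ rows in its $y$-range. The seeds in these rows contain a clump, an excess set at $j$ or $j'$, an up-key for $j$, or a down-key for $j'$. In the last two cases we may also require that the $x$-range of the key is adjacent to at least $K/3$ consecutive active columns.*

*Proof.* By Lemma 4 and symmetry, we may assume these rows contain a $K$-cluster $S'\subset S$ of $Q\cap\{y\ge j\}$. If $S'$ fails to touch some wall, it is a cluster of an orthant of rank two, and we get a clump. Otherwise it lies within distance $4K$ of the edge. If it has more than $a$ seeds, we get an excess set. If not, Lemma 6 gives a key with at least $(K-2a)/2\ge K/3$ consecutive active columns on one side. ∎

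The lemma also holds with $x$ and $y$ exchanged.

We next estimate the probability of finding keys. For fixed $\varepsilon\in(0,1)$ and $x\ge x(\varepsilon)$, Janson's inequality gives
$$\mathbb P(A\text{ has no up-key for a given row in }x\text{ given consecutive columns})\le e^{-(1-\varepsilon)\kappa(a)p^ax}.\tag{2}$$
Indeed, there are at least $\kappa(a)(x-\rho)$ such keys, and intersecting pairs contribute $O(xp^{a+1})$.

When $a=b$, define
$$g(t)=-\log(1-e^{-\kappa(a)t})\quad\text{if }a\ge2,\qquad g(t)=-\log\beta(t)\quad\text{if }a=1.$$
For $a\ge2$ we have $\int_0^\infty g=\pi^2/(6\kappa(a))$.

**Lemma 8.** *Let $a=b$. The function $g$ is positive, decreasing, convex and integrable. Fix $m$ consecutive rows and $x$ consecutive columns, and let $P_m$ be the probability that $A$ contains, within these columns, an up-key for each of the rows.*

1. *If $x\ge x(\varepsilon)$, then $P_m\ge\exp(-(m+1)g((1-\varepsilon)p^ax))$.*
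2. *Put $\hat p=-\log(1-p^a)$. If $a=1$, then $P_m\le e^{-mg(\hat px)}$. If $a\ge2$, the same bound holds for the event that the keys can be chosen pairwise disjoint.*

*Proof.* Let $a\ge2$. The properties of $g$ are elementary, and part 1 follows from (2) and Harris. By Harris, a given row has no key with probability at least $(1-p^a)^{\kappa(a)x}$. So part 2 follows from BK.

Let $a=1$, and put $s=r-1$ and $w=(1-p)^x$. Row $j$ has a key exactly when $A$ meets its own segment $\{y=j,z=0\}$, or the segment of row $j+1$, or one of $r-2$ further segments in row $j$. Conditioning on the $s$ segments in the first row gives
$$P_m=(1-w^s)P_{m-1}+w^s(1-w)P_{m-2},\qquad P_{-1}=P_0=1 .$$
By (1) and induction, $\beta^{m+1}\le P_m\le\beta^m$ with $\beta=\beta(\hat px)$. This gives parts 1 and 2 once the properties of $g$ are known.

From (1), $1-w^s\le\beta<1$, so $g$ is positive and integrable. Put $\gamma=1-\beta$ and
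$$D=1+w^s-2\gamma=\sqrt{(1-w^s)^2+4w^s(1-w)}.$$
Differentiating (1) in $t$ gives $\beta'=sw^s\zeta$, where $D\zeta=(1+1/s)w-\gamma>0$. So $g$ is decreasing. Differentiating again gives
$$-\frac{D\beta''}{s^2w^s}=2w^s\zeta(\zeta-1)+(1+1/s)^2w-\gamma\ \ge\ \zeta\big(D-2w^s(1-\zeta)\big).$$
Since $\beta\ge1-w^s\ge sw^{s-1}(1-w)$, we have $w^s-\gamma=w^s(1-w)/\beta\le w/s$. Hence
$$D(1-\zeta)=1-w+(w^s-\gamma)-w/s\le1-w,$$
and so $2w^sD(1-\zeta)\le D^2$. Thus $\beta''\le0$, and $g$ is convex. ∎

## 4. The cost of nucleation

For $2\le m\le d$, let $\pi_m(n)$ be the supremum, over orthants $Q$ of rank at least $m$ and sites $v$, of the probability that an $n$-cluster of $Q$ containing $v$ occurs.

**Proposition 9.** $\pi_2(k)\le e^{-(1-o(1))W}$.

By adding distant walls and using symmetry, we may take $Q=\mathbb Z^2\times\mathbb N^{d-2}$, with free reaches $a\le b$. Write $\kappa=\kappa(a)$, and put
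$$W_{a,b}=2p^{-a}\int_0^\infty g\quad\text{if }a=b,\qquad W_{a,b}=\frac{(b-a)^2}{2\kappa}\,p^{-a}\Lambda^2\quad\text{if }a<b.$$
Then $W=W_{a_1,a_2}$. Since $a\ge a_1$ and $b\ge a_2$, we have $W_{a,b}\ge W$ for small $p$.

Let $\Omega$ be the set of sites of $Q$ within distance $3k$ of $v$. In this section all clusters lie in $\Omega$, and we delete from $A$ all sites outside $\Omega$. There are $p^{-O(1)}$ boxes in $\Omega$. We take $K$ so large that
$$\mathbb P(A\text{ contains a clump})\le Ck^dp^{K/\rho}\le p^{K/(2\rho)}\le p.\tag{3}$$
Call an event *negligible* if its probability is at most $e^{-2W}$.

Put $h=p^{-a_1}\Lambda^2$, and call a cluster *tall* if $\ell_i\ge h$ in some non-free direction $i$. By Lemma 4, an occurring tall cluster gives a clump in each of $\lfloor h/5K\rfloor$ consecutive disjoint slabs. By (3) and independence, this has probability at most $Ck\,p^{\lfloor h/5K\rfloor}$, which is negligible.

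It therefore suffices to bound the probability of an occurring $k$-cluster that is not tall by $e^{-(1-o(1))W_{a,b}}$, up to boundedly many negligible events.

### 4.1 Equal reaches

Let $a=b$ and fix $\varepsilon\in(0,1)$. Choose $\delta,B>0$ with $\int_0^Bg(t+\delta)\,dt\ge(1-\varepsilon)\int_0^\infty g$. Then choose $\Sigma$ with $\Sigma\, g(B+\delta)\ge2\int_0^\infty g$. Put $\tilde g(u)=g(p^au+\delta)$. For a rectangle $R\subset\mathbb Z^2$ with $x$ columns and $y$ rows, define
$$s(R)=x+y,\qquad \Phi(R)=\int_0^{x+y}\tilde g\big(\min(u/2,x,y)\big)\,du .$$

We need three properties of $\Phi$. First, if $R'\subset R$ has dimensions $x'\times y'$, then
$$\Phi(R)-\Phi(R')\le(y-y')\tilde g(x')+(x-x')\tilde g(y').\tag{4}$$
Indeed, for $x\le y$ we have $\Phi=2\int_0^x\tilde g+(y-x)\tilde g(x)$. So $\partial_y\Phi=\tilde g(x)$, and $\partial_x\Phi=\tilde g(x)+(y-x)\tilde g'(x)\le\tilde g(y)$ by convexity. By symmetry, $\partial_y\Phi\le\tilde g(x)$ and $\partial_x\Phi\le\tilde g(y)$ everywhere, which gives (4).

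Second, if $R_1,R_2\subset R$ and $s(R)\le s(R_1)+s(R_2)+2\rho$, then
$$\Phi(R)\le\Phi(R_1)+\Phi(R_2)+2\rho g(\delta).\tag{5}$$
This holds because the integrand is at most $g(\delta)$ and is nonincreasing in $u$, $x$ and $y$.

Third,
$$s(R)\ge\Sigma p^{-a}\quad\Longrightarrow\quad\Phi(R)\ge(1-\varepsilon)W_{a,a}.\tag{6}$$
This follows from the choice of $B$ if $\min(x,y)\ge Bp^{-a}$, and from the choice of $\Sigma$ otherwise.

The *shadow* of a cluster is the product of its $x$-range and its $y$-range. A site lies *over* a planar set if its $(x,y)$-projection is in that set.

**Lemma 10.** *There is $\eta>0$ with the following property. Let $R'\subset R$ satisfy $s(R)\le3\Sigma p^{-a}$ and $s(R)-s(R')\le\eta p^{-a}$. Then there is an event $\mathcal D(R',R)$, determined by the sites over $R\setminus R'$, that holds whenever a cluster with shadow $R$ occurs, and*
$$\mathbb P(\mathcal D(R',R))\le Ce^{-(1-\varepsilon)(\Phi(R)-\Phi(R'))}.$$

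*Proof.* Let $n$ be a large constant. Among the rows of $R$ that miss $R'$, choose at least $(y-y')/n-2$ disjoint *bands* of $n$ consecutive rows. The *core* of a band is its part in the columns of $R'$. For each band define two events.

* $\mathcal E$: over the band, $A$ contains a clump, an excess set at one of its rows, or a key for one of its rows that does not lie entirely over the core.
* $\mathcal G$: for some $0\le m\le n$, over the core, $A$ contains up-keys for the first $m$ rows and down-keys for the last $(n-m-5K)_+$ rows. If $a\ge2$, these keys are pairwise disjoint.

Suppose a cluster with shadow $R$ occurs and $\mathcal E$ fails. Let $m$ be maximal such that the first $m$ rows have up-keys over the band. Lemma 7, applied with $j$ equal to the next row, supplies the required down-keys. If $a\ge2$, keys for different rows are different sets, so two that intersect would contain an excess set. Hence $\mathcal G$ holds.

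The up-keys and down-keys in $\mathcal G$ use disjoint sets of rows, and $\hat px'\le p^ax'+\delta$. So Lemma 8 gives
$$\mathbb P(\mathcal G)\le(n+1)e^{-(n-5K)\tilde g(x')}.$$
A union bound gives $\mathbb P(\mathcal E)\le C(p+\eta)=:\xi$, with $C$ independent of $\eta$. Also $g(3\Sigma+\delta)\le\tilde g(x')\le g(\delta)$. We can therefore choose $n$, and then $\eta$, so that
$$\mathbb P(\mathcal G)+\sqrt\xi\le e^{-(1-\varepsilon)n\tilde g(x')}.$$

Do the same with bands of columns. Let $\mathcal D(R',R)$ be the event that $\mathcal E\cup\mathcal G$ holds for every band.

Fix a set $\mathcal T$ of bands. At least half of them have the same orientation. The events $\mathcal E$ for that half, together with the events $\mathcal G$ for all bands outside $\mathcal T$, depend on pairwise disjoint sets of sites. Therefore, indexing bands by $J$,
$$\mathbb P(\mathcal D)\le\sum_{\mathcal T}\xi^{|\mathcal T|/2}\prod_{J\notin\mathcal T}\mathbb P(\mathcal G_J)=\prod_J\big(\mathbb P(\mathcal G_J)+\sqrt\xi\big).$$
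The lemma follows from (4). ∎

Let $F(R)$ be the probability that a cluster with shadow $R$ occurs. We claim that for each integer $m\ge0$ there is a constant $C_m$ such that
$$F(R)\le p^{-C_m}e^{-(1-\varepsilon)\Phi(R)}\quad\text{whenever }s(R)\le\min(m\eta,3\Sigma)p^{-a}.\tag{7}$$
For $m=0$ there is nothing to prove.

For the induction step, take an occurring cluster with shadow $R$. Choose a minimal subcluster whose shadow $R'$ has $s(R')\ge s(R)-\eta p^{-a}$. By Lemmas 3 and 5, it is either a single site or the union of two disjoint subclusters. In the second case their shadows $R_1,R_2\subset R'$ satisfy the hypothesis of (5), and $s(R_i)<s(R)-\eta p^{-a}$. By BK and independence,
$$F(R)\le\sum_{|R'|=1}\mathbb P(\mathcal D(R',R))+\sum_{R',R_1,R_2}\mathbb P(\mathcal D(R',R))F(R_1)F(R_2),$$
where the sums run over the $p^{-O(1)}$ choices just described. A single site has $\Phi\le2g(\delta)$. So Lemma 10, (5) and the induction hypothesis give (7).

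A $k$-cluster that is not tall has a shadow with $s\ge k$. As in Lemma 3, it has a subcluster whose shadow satisfies $\Sigma p^{-a}\le s\le3\Sigma p^{-a}$. By (6) and (7), such a subcluster occurs with probability at most $p^{-C}e^{-(1-\varepsilon)^2W_{a,a}}$. Since $\varepsilon$ is arbitrary, this proves Proposition 9 when $a=b$.

### 4.2 Unequal reaches

Let $a<b$. Choose large integers $M$, then $n$, then $K$. Put
$$\varepsilon=\frac{b-a}{M},\qquad Y_i=p^{-a-i\varepsilon},\qquad X=p^{-a}\Lambda^{3/2},\qquad\Delta=\Big\lfloor\frac{\varepsilon\Lambda p^{-a}}{(1+\varepsilon)\kappa n}\Big\rfloor .$$
Partition the columns into fixed *blocks* of $n$ consecutive columns. A block is *full* for a cluster if all its columns are active. We show that a long cluster needs many full blocks, and that each full block is costly.

**Lemma 11.** *It is negligible that a cluster with $\ell_y\le3Y_{M-1}$ and $\ell_x\ge X$ occurs.*

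*Proof.* Fix its bounding box, and apply Lemma 7 with $x$ and $y$ exchanged. Each group of $5K$ consecutive columns of the box contains either a clump in $A$, or $b$ sites of $A$ of diameter at most $3K$ within distance $4K$ of $\{z=0\}$. This has probability at most $p+CY_{M-1}p^b\le Cp^\varepsilon$. Disjoint groups are independent. So the total probability is at most $p^{-C}(Cp^\varepsilon)^{\lfloor X/5K\rfloor}\le\exp(-cp^{-a}\Lambda^{5/2})$. ∎

**Lemma 12.** *For $2\le i<M$, it is negligible that a cluster with $\ell_x<X$, $\ell_y\ge Y_i$ and at most $(i-1)\Delta$ full blocks occurs.*

*Proof.* Fix the bounding box $\Pi$ and the set of full blocks. There are at most $p^{-C}2^X$ choices.

A *long run* is a maximal interval of columns from full blocks that has at least $K/4$ columns. Call a key *relevant* if its $x$-range is within distance $n$ of a long run. Since $K$ is large compared with $n$, the keys supplied by Lemma 7 are relevant. A long run of $u$ columns accounts for at most $\kappa(u+2n+\rho)\le(1+\varepsilon)\kappa u$ relevant up-keys per row. So each row has at most
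$$(1+\varepsilon)\kappa n(i-1)\Delta\le(i-1)\varepsilon\Lambda p^{-a}$$
relevant up-keys.

Call a row *up-closed* if $A\cap\Pi$ contains no relevant up-key for it and no excess set at it. Define *down-closed* similarly. By Harris, each of these events has probability at least
$$(1-p^a)^{(i-1)\varepsilon\Lambda p^{-a}}(1-p^{a+1})^{CX}\ge\tfrac12p^{(i-1)\varepsilon}=:\mu .$$
Each depends only on the rows within distance $4K$.

Consider a stretch of $2\lceil1/\mu\rceil$ consecutive groups of $9K$ rows of $\Pi$, and take a middle row from each group. With probability at least $(1-e^{-1})^2-p\ge1/3$, all of the following hold:

* one of these rows in the first half is up-closed;
* one of these rows in the second half is down-closed;
* the stretch contains no clump in $A$.

By Lemma 7 the cluster cannot then occur. The box $\Pi$ contains at least $c\mu Y_i=\frac c2p^{-a-\varepsilon}$ disjoint stretches, and these are independent. The total probability is therefore at most $p^{-C}2^X(2/3)^{cp^{-a-\varepsilon}/2}$, which is negligible. ∎

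**Lemma 13.** *Let $Y\ge p^{-a}$. Let $\Pi\subset\Omega$ be a box with at most $4Y$ rows and at most $h+1$ values of each non-free coordinate. For each block $I$ there is an event $\mathcal H(I,\Pi)$, determined by the sites in the columns of $I$, that holds whenever $I$ is full for an occurring cluster in $\Pi$, and*
$$\mathbb P(\mathcal H(I,\Pi))\le(\Lambda^{2d}Yp^b)^{n-a-1}.$$

*Proof.* Let $I$ be full for an occurring cluster $S\subset\Pi$, and suppose that the columns of $I$ contain no clump in $A$. Put $J_n=I$. For $m=n,n-1,\dots,a+2$, let $v_m$ be the first new site of $S$ in one of the two end columns of $J_m$. Remove its column from $J_m$ to obtain $J_{m-1}$.

The site $v_m$ has $2a$ neighbours along the $x$-axis and at most $r-a-b$ neighbours outside $Q$. It is also the first new site in its column. So it has a set $U_m$ of $b-a$ neighbours that are seeds in its own column.

In the domain $Q\cap\{x\in J_m\}$, take the seeds and the new sites that precede $v_m$. The neighbours of $v_m$ in this set lie in a single component $S_m$, which is a cluster of that domain. Its new sites avoid the end columns of $J_m$. Since $m\ge a+2$, they have $o_x<a$. Thus Lemma 5 applies to $S_m$ and its subclusters in every direction except $x$, while $\ell_x(S_m)<n<K$. As there is no clump, Lemma 3 gives $\operatorname{diam}S_m<K$.

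Let $u$ be the first new site of $S_m\cup\{v_m\}$. Since $o_x(u)\le a$, it has a set $V_m\subset S_m$ of
$$t(u)=b+\sum_{l\text{ non-free in }Q}\min(u_l,a_l)$$
neighbours that are seeds.

Now define $Z_{a+2},\dots,Z_n$ in this order. Put $Z_m=V_m$ if $V_m$ misses all the earlier sets, and $Z_m=U_m$ otherwise. In the second case $U_m$ lies within distance $K$ of a site of an earlier set, because $U_m\cup V_m\subset S_m$. It also misses the earlier sets, because they lie in the columns $J_{m-1}$. So the $Z_m$ are disjoint subsets of $A$ in the columns of $I$, and each is of one of two types:

1. a set of $t(u)$ neighbours of some site $u\in\Pi$ in the columns of $I$;
2. a set of $b-a$ sites within distance $K$ of a site of an earlier set.

Let $\mathcal H(I,\Pi)$ be the event that, in the columns of $I$, the set $A$ contains a clump or such a sequence. Given the earlier sets, the sum of $p^{|Z_m|}$ over all choices of $Z_m$ is at most
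$$CYp^b\prod_{l\text{ non-free}}\big(a_l+(h+1)p^{a_l}\big)+Cp^{b-a}\le C\Lambda^{2d-4}Yp^b .$$
Here we used $hp^{a_l}\le\Lambda^2$ and $Y\ge p^{-a}$. So a sequence exists with probability at most $(C\Lambda^{2d-4}Yp^b)^{n-a-1}$. By (3), a clump has probability at most $p^{bn}$ when $K$ is large. Adding the two bounds proves the lemma. ∎

Suppose now that a $k$-cluster that is not tall occurs, and that the negligible events of Lemmas 11 and 12 fail. Take a $Y_{M-1}$-cluster inside it. By Lemma 11 this has $\ell_x<X$. Since $X,h<Y_{M-1}$, it has $\ell_y\ge Y_{M-1}$.

For each $2\le i<M$, Lemma 3 gives a subcluster of it with $Y_i\le\ell_y\le3Y_i$. Let $\Pi_i$ be the bounding box of this subcluster. By Lemma 12, the subcluster has more than $(i-1)\Delta$ full blocks. So we can successively choose pairwise disjoint families $\mathcal F_2,\dots,\mathcal F_{M-1}$, each of $\Delta$ blocks, such that $\mathcal H(I,\Pi_i)$ holds, with $Y=Y_i$, for every $I\in\mathcal F_i$.

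There are at most $p^{-C}2^{MX}=e^{o(W_{a,b})}$ choices of the boxes and families. For each choice the events $\mathcal H$ are independent, since the blocks are disjoint. As $Y_ip^b=p^{(M-i)\varepsilon}$, the total probability is at most
$$e^{o(W_{a,b})}\prod_{i=2}^{M-1}\big(\Lambda^{2d}p^{(M-i)\varepsilon}\big)^{(n-a-1)\Delta}
=\exp\left(-\Big(\frac{n-a-1}{n}\cdot\frac{(M-1)(M-2)}{(1+\varepsilon)M^2}+o(1)\Big)W_{a,b}\right).$$
Since $M$ and $n$ can be taken arbitrarily large, this completes the proof of Proposition 9. ∎

## 5. Small cubes are not filled

Let $m\ge3$, and let $N\ge n\ge\rho$ be integers. Consider an $N$-cluster containing $v$, in an orthant of rank at least $m$. It lies in a cube of side $7N$ about $v$, and it has $\ell_i\ge N$ for some $i$. There are at most $7dN$ choices of $i$ and of the start of its $i$-range.

This range contains $\lfloor N/5n\rfloor$ disjoint intervals of $5n$ integers. By Lemma 4, each corresponding slab of the cube contains an $n$-cluster of one of two specified orthants, each of rank at least $m-1$. The events that such clusters occur are independent for different slabs. If each has probability at most $q$, then
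$$\pi_m(N)\le7dN\,q^{\lfloor N/5n\rfloor}.\tag{8}$$
We may always take $q=2(7N)^d\pi_{m-1}(n)$.

Fix a small $\varepsilon>0$, and put
$$n_2=k^2,\qquad n_m=\big\lceil\exp_{m-2}\big((1-m\varepsilon)W/2\big)\big\rceil\quad(3\le m\le d+1).$$
By Lemma 3 and Proposition 9,
$$\pi_2(n_2)\le(7n_2)^d\pi_2(k)\le e^{-(1-o(1))W}.\tag{9}$$
If $d\ge3$, then (8) with $N=k^2$ and $n=k$ gives
$$\pi_3(n_2)\le7dk^2\,2^{-\lfloor k/5\rfloor}\le e^{-dW}.\tag{10}$$

We claim that
$$\pi_m(n_m)\le\exp\big(-n_m^{1-o(1)}\big)\qquad(3\le m\le d).\tag{11}$$
Since $\log n_{m+1}\le n_m^{1-c}$, this implies that $n_{m+1}^d\pi_m(n_m)\to0$.

For $m=3$, apply (8) with $N=n_3$ and $n=n_2$, and bound $q$ more carefully. If the relevant orthant has rank two and the $n_2$-cluster touches all its walls, then the cluster lies within distance $4n_2$ of the two-dimensional edge. Otherwise it is a cluster of one of at most $d$ orthants of rank at least three. So by (9) and (10) we may take
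$$q=2(7n_3)^2(5n_2)^{d-2}\pi_2(n_2)+2d(7n_3)^d\pi_3(n_2)=o(1).$$
As $n_2=n_3^{o(1)}$, this proves (11) for $m=3$.

If (11) holds for some $m<d$, apply (8) with $N=n_{m+1}$ and $n=n_m$. The general choice of $q$ tends to zero, and $n_m=n_{m+1}^{o(1)}$. This gives (11) for $m+1$.

We can now bound $P(L,p)$ for all $L\le n_{d+1}$. By Lemma 3, $P(L,p)\le L^d\pi_d(n)$ whenever $\rho\le n<L$. Also $\pi_d\le\pi_m$ for $m\le d$. Let $K$ be a large constant.

* If $L\le K$, then $P(L,p)\le K^dp\to0$.
* If $K<L\le n_2$, a filled cube contains a clump in $A$. So $P(L,p)\le Ck^{2d}p^{K/\rho}\to0$.
* If $n_2<L\le n_3$, then $P(L,p)\to0$ by (9) when $d=2$, and by (10) when $d\ge3$.
* If $n_m<L\le n_{m+1}$ with $3\le m\le d$, then $P(L,p)\to0$ by (11).

Since $W/2=\lambda f(p)$ and $\varepsilon$ is arbitrary, this proves the first half of Theorem 1.

## 6. Large cubes are filled

For nonempty $F\subset[d]$, an *$F$-box* is an axis-parallel box that extends only in the directions of $F$. It is *plainly filled* if the process confined to the box, with threshold $\sum_{i\in F}a_i$, infects all of it. It is *filled with help* if this happens when each site $v$ may also count the sites $v+je_l\in A$ with $l\notin F$ and $1\le j\le a_l$. Both events are increasing. For $F=[d]$, both are the event in the definition of $P(L,p)$.

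### 6.1 Nucleation

**Lemma 14.** *The square $[k]^2$ in directions $1,2$ is filled with help with probability at least $e^{-(1+o(1))W}$.*

*Proof.* Write $a=a_1$, $b=a_2$ and $\kappa=\kappa(a)$, and fix $0<\varepsilon<1/2$. Suppose $[x]\times[y]$ is infected and $b\le y<k-\rho$. Then an up-key in $A$ for row $y+1$, within the columns $[x]$, infects $[x]\times\{y+1\}$. Likewise, $a$ consecutive sites of $A$ in that segment infect it, for any $b\le y<k$. The analogous statements hold for columns. We combine the requirements below using Harris.

*Case $a=b$.* Put $n=\lceil p^{-1/4}\rceil$, and let $J$ be maximal with $Jn\le k-\rho$. Require that $A$ contains $[n]^2$ and the first $a$ sites of each of the last $k-Jn$ rows and columns. For $1\le j<J$, require that rows $jn+1,\dots,(j+1)n$ have up-keys within the first $jn$ columns, and the same with rows and columns exchanged.

The square is then filled. By Lemma 8 and the monotonicity of $g$, the probability is at least
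$$p^{Cn^2}\exp\Big(-2(n+1)\sum_{j\ge1}g\big((1-\varepsilon)p^ajn\big)\Big)\ge\exp\Big(-\frac{1+o(1)}{1-\varepsilon}W\Big).$$

*Case $a<b$.* Put $\nu=(1-\varepsilon)\kappa p^a$, $x_0=\lceil p^{-a}\rceil$ and $y_x=\min(k,\lceil p^{-a}e^{\nu x}\rceil)$. Require the following.

1. $A$ contains the first $a$ columns and the first $b$ rows of $[x_0]\times[y_{x_0}]$. It also contains the first $a$ sites of each of the last $\rho$ rows of the square.
2. For $x_0<x\le k$, each row $j\in(y_{x-1},y_x]$ with $j\le k-\rho$ has an up-key within the columns $[x]$.
3. For $x_0\le x<k$, the segment $\{x+1\}\times[y_x]$ contains $b$ consecutive sites of $A$.

The rectangles $[x]\times[y_x]$ are then infected in turn, ending with $[k]^2$.

Requirement 1 has probability $e^{-O(p^{-a}\Lambda)}$. By (2), row $j$ fails requirement 2 with probability at most $e^{-\nu x}\le\min(e^{-1/2},2p^{-a}/j)$. So requirement 2 also has probability $e^{-O(p^{-a}\Lambda)}$.

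For a given $x$, requirement 3 holds with probability at least $1-\exp(-p^b\lfloor y_x/b\rfloor)$. The values of $x$ with $y_x=k$ together contribute a factor $1-o(1)$. Each of the other $O(p^{-a}\Lambda)$ values contributes at least $c\min(1,p^{b-a}e^{\nu x})$. Finally,
$$\sum_{x\ge1}\big((b-a)\Lambda-\nu x\big)_+\le\frac{(b-a)^2\Lambda^2}{2\nu}=\frac W{1-\varepsilon}.$$
Since $p^{-a}\Lambda=o(W)$ and $\varepsilon$ is arbitrary, the lemma follows. ∎

### 6.2 Growth by faces

Suppose an $F$-box with all sides at least $a_d$ is infected. Each site of an adjacent layer in direction $\pm e_i$, for $i\in F$, has $a_i$ neighbours in the box. So the layer becomes infected if it is plainly filled as an $(F\setminus\{i\})$-box. Also, a layer with all sides at least $u$ is a union of cubes of side $u$. This gives the following principle, for either sense of "filled".

**(G)** *Suppose an $m$-dimensional box contains a filled $m$-dimensional cube of side $u\ge a_d$, and all its $(m-1)$-dimensional cubes of side $u$ are plainly filled. Then the box is filled.*

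**Lemma 15.** *Put $t_0=a_d$. There are scales $t_1=k$ and $t_m=\lceil\exp_{m-1}(p^{-C_m})\rceil$ for $2\le m\le d$, and a constant $c>0$, such that the following hold for $1\le m\le d$.*

1. *Every $m$-dimensional cube is plainly filled with probability at least $\theta_m:=\frac12p^{t_{m-1}^m}$.*
2. *If its side is $L\ge t_m$, this probability is at least $1-e^{-L^c}$.*
3. *Let $m\ge2$. Fix $m$ directions and a sense of "filled", and let $\vartheta(u)$ be the probability that a cube of side $u$ is filled. If $L\ge u\ge u_0\ge t_{m-1}$, then $\vartheta(u)\ge\vartheta(u_0)/2$ and*
$$1-\vartheta(L)\le\exp\big(-\tfrac12\vartheta(u_0)\lfloor L/u\rfloor^m\big)+mL^me^{-u^c}.\tag{12}$$

*Proof.* A segment is plainly filled if it lies in $A$ or contains $a_d$ consecutive sites of $A$. This gives parts 1 and 2 for $m=1$.

Assume part 2 for $m-1$. Consider the event that, for every $u\ge u_0$, all $(m-1)$-dimensional cubes of side $u$ in $[u+1]^m$ are plainly filled. It is increasing, and fails with probability at most $\sum_{u\ge u_0}m(u+1)^me^{-u^c}\le1/2$. So (G) and Harris give $\vartheta(u)\ge\vartheta(u_0)/2$.

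A cube of side $L$ contains $\lfloor L/u\rfloor^m$ disjoint cubes of side $u$, and these are filled independently. Thus (G) gives (12), which proves part 3.

For $u\le t_{m-1}$ we have $\vartheta(u)\ge p^{t_{m-1}^m}$, so part 1 follows. Part 2 follows from (12) with $u_0=t_{m-1}$ and $u=\lfloor\sqrt L\rfloor$, on taking $C_m$ large and decreasing $c$. ∎

The second half of Theorem 1 is the case $m=d$ of the next proposition.

**Proposition 16.** *For $2\le m\le d$ and $0<\varepsilon<1$ there is $c>0$ with the following property. If $L\ge\exp_{m-1}((1+\varepsilon)W/2)$, then the cube $[L]^m$ in directions $1,\dots,m$ is filled with help with probability at least $1-e^{-L^c}$.*

*Proof.* Let $\vartheta$ refer to filling with help in these directions. For $m=2$, Lemma 14 gives $\vartheta(k)\ge L^{-2+\varepsilon}$. Apply (12) with $u_0=k$ and $u=\lceil L^{\varepsilon/4}\rceil$.

Let $m\ge3$, and assume the result for $m-1$. Put
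$$n=\big\lceil\exp_{m-2}\big((1+\varepsilon/2)W/2\big)\big\rceil,\qquad N=\max\big(t_{m-1},\,n^2\lceil1/\theta_{m-1}\rceil\big).$$
For every constant $C$ we have $\exp_{m-3}(p^{-C})=n^{o(1)}$. Hence $t_{m-2}$, $\log(1/\theta_{m-1})$ and $\log N$ are all $n^{o(1)}$. Consider the following events in $[N]^m$.

* (a) Every $(m-2)$-dimensional cube of side $n$ is plainly filled.
* (b) Every $(m-1)$-dimensional box with side $N$ in direction $m$ and all other sides $n$ contains a plainly filled $(m-1)$-dimensional cube of side $n$.
* (c) Every layer $[n]^{m-1}\times\{j\}$ with $j\le N-a_m$ is filled with help.
* (d) The cube $[n]^m$ and the last $a_m$ layers $[n]^{m-1}\times\{j\}$ are plainly filled.

Each of (a), (b) and (c) consists of $e^{n^{o(1)}}$ conditions, and each condition fails with probability at most $e^{-n^c}$. For (a) this is part 2 of Lemma 15. For (b) the failure probability is at most $(1-\theta_{m-1})^{\lfloor N/n\rfloor}\le e^{-n}$. For (c) it is the induction hypothesis. So these three events hold with probability $1-o(1)$.

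For (d), build $[n]^m$ from $[a_d]^m$ by adding at most $mn$ layers, cycling through the directions. Each layer is a union of at most $2^m$ cubes of dimension $m-1$. By Harris, (d) has probability at least $p^C\theta_{m-1}^{Cn}=\exp(-n^{1+o(1)})$.

Suppose all four events hold. By (c) and (d), the box $[n]^{m-1}\times[N]$ is infected layer by layer. Here the help that a layer in (c) receives in direction $m$ comes from sites of $A$ inside the box. By (a) and (G), every box in (b) is plainly filled. Each layer needed to widen $[n]^{m-1}\times[N]$ to $[N]^m$ is a union of such boxes. Hence $[N]^m$ is filled with help, and Harris gives
$$\vartheta(N)\ge\exp(-n^{1+o(1)}).$$

The hypothesis on $L$ implies $\log L\ge n^{1+\varepsilon/3}$. So $\vartheta(N)\ge L^{-o(1)}$ and $N\le\sqrt L$. Applying (12) with $u_0=N$ and $u=\lfloor\sqrt L\rfloor$ completes the induction, and with it the proof of Theorem 1. ∎
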